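\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\proof}{\noindent{\bf Proof.}\ }
\newcommand{\prfe}{\hspace*{\fill}$\Box$\par\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\sch}{\mathcal{S}}
\newcommand{\sol}{\mathsf{s}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent{\em #1}}

\begin{document}

\title{A converse to the energy-Casimir stability theorem\\
for the Vlasov-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The energy-Casimir method proves that steady states which minimize a
conserved functional are nonlinearly stable. We ask whether any other
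steady state can be stable. For smooth, spatially homogeneous
equilibria of the three dimensional periodic Vlasov-Poisson system the
answer is no. Every such equilibrium which is not a nonincreasing
function of $|v-c|$, for some $c\in\R^3$, is Lyapunov unstable under
bounded perturbations which are small in mass and energy. This holds
for attractive and repulsive forces, and it includes linearly stable,
Landau damped equilibria such as anisotropic Maxwellians. In the
repulsive case we obtain a necessary and sufficient condition for
nonlinear stability. The instability is not driven by a growing mode. A
damped wave is revived again and again by plasma echoes, and the signals
which trigger the echoes are stored in the initial data.
\end{abstract}

\section{Introduction}

The aim of this paper is to determine the reach of the energy-Casimir
method in a situation where all candidates for stability can be listed.
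We consider the Vlasov-Poisson system
\begin{equation}\label{vp}
\partial_t f+v\cdot\nabla_x f+E\cdot\nabla_v f=0,\qquad
E=\FF f:=\kappa\,\nabla\Delta^{-1}(\rho_f-\rho_{\rm av}).
\end{equation}
Here $x\in\T^3=(\R/2\pi\Z)^3$, $v\in\R^3$, $\rho_f=\int f\,dv$, and
$\rho_{\rm av}$ is the spatial average of $\rho_f$. The constant $\kappa$
is positive for a plasma and negative for a gravitating gas. Every
function $\mu=\mu(v)\geq0$ is a steady state. Solutions conserve the
momentum and the energy-Casimir functionals
\[
\iint Q(f)\,dv\,dx+\frac12\iint|v|^2f\,dv\,dx+\frac1{2\kappa}\int|E|^2dx .
\]

The nonlinear stability theorems for this system rest on these
conservation laws. For isolated stellar systems one constructs stable
states as minimizers, cf.\ \cite{R02,R07} and the references there, and
rearrangement arguments cover the isotropic models which decrease with
the particle energy \cite{LMR}. For a periodic plasma the corresponding
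states are the nonincreasing functions of $|v-c|$. Their stability goes
back to Gardner \cite{Ga} and was proved in \cite{MP,BR,R94}.

Linear theory admits many more states. The condition of Penrose
\cite{Pe} only involves one dimensional marginals of $\mu$, and in the
plasma case it holds for every Gaussian, however anisotropic. Such
equilibria are even asymptotically stable under perturbations which are
small in an analytic or Gevrey norm \cite{MV,BMM}. The question remains
whether they are stable in the norms of the energy-Casimir theory. For
anisotropic galaxies the analogous question of a sharp criterion is
raised in \cite{LMR}.

We prove that they are not: {\em a homogeneous equilibrium can only be
stable if it is of Gardner's type.} To our knowledge, previous proofs of
Lyapunov instability for (\ref{vp}) require a growing mode, cf.\
\cite{GS}. It is known that Penrose stable equilibria can be approximated
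in weak norms by linearly unstable ones \cite{HM} and by undamped waves
\cite{LZ}, and that echo chains obstruct damping estimates in Sobolev
spaces \cite{Be}. These results do not move the solution a fixed
distance away from the equilibrium. Closest in spirit is the work of
Shnirelman \cite{Sh}, who connects steady ideal flows by means of an
arbitrarily small exterior force. No exterior force is used here.

The mechanism is as follows. If $\mu$ is not of Gardner's type, then some
plane wave is in resonance with two groups of particles whose
distributions have opposite slopes. As the wave is damped, it leaves a
phase-mixed imprint on each group. We discard the imprint on the first
group and refocus the imprint on the second one by an echo \cite{GOM}.
Because of the opposite slopes, this imprint alone is strong enough to
restore the wave. The cycle can thus be repeated, and the first group
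diffuses a little in velocity each time. The field which triggers an
echo after a time $T$ has size $1/T$, so echoes are cheap. The idea that
fine-grained fluctuations cause collision-like transport appears in the
physics literature \cite{KP,Du}.

The paper proceeds as follows. In the next section we state the result
and select the wave and the two groups. Section~3 provides the damped
wave; this is the only place where we use nonlinear Landau damping.
Section~4 shows that an accurate two dimensional approximate solution is
close to an exact three dimensional one. There we gain control by
linearizing about an auxiliary trajectory, an idea borrowed from Coron's
return method, cf.\ \cite{Co,Gl}. In Section~5 we construct the echo,
and in Section~6 we iterate it. The last section comments on what
remains open.

\section{The main result}

Let $\jb v=(1+|v|^2)^{1/2}$. By an {\em equilibrium} we mean a smooth
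function $\mu=\mu(v)\geq0$ which is $O(\jb v^{-6})$ together with all its
derivatives. It is {\em monotone} if $\mu(v)=\phi(|v-c|)$ with $c\in\R^3$
and $\phi$ nonincreasing. Classical solutions are $C^1$, with $f$ and
$\nabla_{x,v}f$ of order $\jb v^{-6}$ locally uniformly in time.

\begin{theorem}\label{main}
Let $\kappa\neq0$, and let $\mu$ be an equilibrium which is not monotone.
For every $\eta>0$ there exists $\eps_0>0$ with the following property.
For every $\delta>0$ there is a smooth datum $f^\circ\geq0$ with the same
mass as $\mu$ and
\begin{equation}\label{small}
\|f^\circ-\mu\|_\infty\leq\eta,\qquad
\iint\jb v^2\,|f^\circ-\mu|\,dv\,dx\leq\delta ,
\end{equation}
which launches a classical solution of {\rm(\ref{vp})} on some interval
$[0,t_*]$ such that
\[
\|f(t_*)-\mu\|_{L^1}\geq\eps_0,\qquad
\sup_{0\leq t\leq t_*}\|E(t)\|_\infty\leq\delta .
\]
\end{theorem}

By interpolation the perturbation is small in every $L^p$ with
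$p<\infty$. We call $\mu$ {\em stable} if for all $\eta,\eps_0>0$ there
is $\delta>0$ such that nonnegative classical solutions whose data
satisfy (\ref{small}) obey $\|f(t)-\mu\|_{L^1}<\eps_0$ as long as they
exist.

\begin{cor}
For $\kappa>0$ an equilibrium is stable if and only if it is monotone.
\end{cor}

\proof
Necessity is Theorem~\ref{main}. Sufficiency is essentially known
\cite{MP,BR}, and we recall the argument. By Galilean invariance let
$c=0$. Take data which satisfy (\ref{small}) with $\delta_n\to0$, and let
$f_n$ be the corresponding states at arbitrary times. The initial
densities are bounded in $L^{5/3}$ and converge in $L^1$, so the initial
field energies tend to zero. Hence
$\limsup\iint|v|^2f_n\leq\iint|v|^2\mu$.

Let $A_n=\{f_n>\lambda\}$ and $A=\{\mu>\lambda\}$, and let $A_n^*$ be the
product of $\T^3$ and a centered ball with $|A_n^*|=|A_n|$. The flow
preserves measure, so $|A_n|\to|A|$ in $L^1(d\lambda)$. By Fatou's lemma
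the nonnegative quantity $\int_{A_n}|v|^2-\int_{A_n^*}|v|^2$ tends to
zero in $L^1(d\lambda)$. Along a subsequence, $|A_n\triangle A|\to0$ for
a.~e.\ $\lambda$, and therefore $f_n\to\mu$ in $L^1$.
\prfe

The rest of the paper proves Theorem~\ref{main}. The hypothesis on $\mu$
is used through the following observation.

\begin{lemma}\label{geom}
If $\mu$ is not monotone, then there exist $e\in\Z^3\setminus\{0\}$ and a
plane $\{e\cdot v=u_0\}$ on which $e\cdot\nabla\mu$ takes both signs.
\end{lemma}

\proof
Suppose not. By density of the rational directions,
$(e\cdot\nabla\mu(v))(e\cdot\nabla\mu(v'))\geq0$ for all real $e\perp v-v'$.
Thus $v-v'$, $\nabla\mu(v)$, $\nabla\mu(v')$ are linearly dependent. This
means that any two of the lines $v+\R\nabla\mu(v)$, $\nabla\mu(v)\neq0$,
are coplanar. Such a family of lines is contained in a plane, or is
parallel, or passes through one point $c$. The first case is impossible
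since $\{\nabla\mu\neq0\}$ is open, and the second since $\mu$ decays.
Hence $\mu=\phi(|v-c|)$. Planes close to $c$ show that $\phi'$ does not
change sign, so $\mu$ is monotone.
\prfe

We fix such an $e$ and write $\theta=e\cdot x$, $u=e\cdot v$. The index
$\perp$ denotes the component orthogonal to $e$, and $dv_\perp$ is
normalized by $dv=du\,dv_\perp$. For $g=g(\theta,v)$ we denote by
$\bar g=\int g\,dv_\perp$ its {\em marginal} and by $\Pi g$ its average
over $\theta$.

On the plane of Lemma~\ref{geom} we pick a point where $\partial_u\mu\neq0$
and $\bar\mu'(u_0)\,\partial_u\mu\leq0$. Then $\mu>0$ at this point. Let
$B=B_1\cap B_2$ be a small square in the $v_\perp$-plane about it, where
$B_i$ is a strip with normal $\bn_i$, and let
\[
G^0(u):=\int_{v_\perp\notin B}\mu\,dv_\perp .
\]
On a small compact interval $I'$ about $u_0$,
\begin{equation}\label{signs}
(G^0)'\,\bigl((G^0)'-\bar\mu'\bigr)>0,\qquad
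\mu\geq2c_0>0\ \mbox{ on } I'\times B .
\end{equation}
We fix a compact interval $I$ in the interior of $I'$ and a function
$0\leq\chi\in C_c^\infty(B)$ with $\int\chi\,dv_\perp=1$.

If $f$ solves (\ref{vp}) with $\kappa/j^2$ in place of $\kappa$, $j$ an
integer, then $f(jt,jx,v)$ solves (\ref{vp}). So we may assume that
$|\kappa|$ is as small as we like. With $\hat m(t)=\int m(u)e^{-itu}du$ we
require that
\begin{equation}\label{weak}
\mathcal{N}(m):=|\kappa|\int_0^\infty t\,|\hat m(t)|\,dt
\quad\mbox{satisfies}\quad \mathcal{N}(\bar\mu)\leq 1/8 .
\end{equation}

Let $\varpi>0$ be smooth, with $\varpi=1$ on $I'$ and $\varpi(u)=e^{-|u|}$
for large $|u|$. We put
\[
\Omega(v):=\varpi(u)\jb{v_\perp}^{-6},\qquad
\|f\|_k:=\max_{|\alpha|\leq k}\,\sup\,|\partial^\alpha_{x,v}f|/\Omega .
\]
For functions of $(\theta,u)$ the weight is $\varpi$. Until the end of
the proof, data may change sign. A $C^1$ datum with $\|f\|_1<\infty$
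launches a unique classical solution, which can be continued as long as
its field stays bounded; the standard proof \cite[Thm.~1.1]{R07} applies
with the weight $\Omega$ in place of compact support.

Given a bounded function $\Psi(v)$ and numbers $\eps_1,\delta>0$, to be
fixed in Section~6, we call such a datum {\em escaping} if its solution
exists on some interval $[0,t_*]$, has $\|E(t)\|_\infty<\delta$ there,
and satisfies $|\iint\Psi\,(f(t_*)-\mu)|>\eps_1$.

\begin{lemma}\label{open}
Let $f^\circ$ be escaping, and let $f_n^\circ$ be data with
$\sup_n\|f_n^\circ\|_0<\infty$ which converge weakly to $f^\circ$. Then
$f_n^\circ$ is escaping for large $n$.
\end{lemma}

\proof
As long as $t\leq t_*$ and $\|E_n-E\|_\infty\leq1$, the solution $f_n$
exists and $|f_n|\leq C\Omega$. The fields $E_n$ are then equicontinuous
in $(t,x)$, since the densities and currents are bounded. Any limit is a
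weak solution with datum $f^\circ$ which is bounded by $C\Omega$. It
equals $f$, by a Gronwall estimate for the difference in
$L^2(\Omega^{-1}dv\,dx)$ which uses $\|f(t)\|_1\leq C$. Hence
$E_n\to E$ uniformly on $[0,t_*]$ and $f_n(t_*)\rightharpoonup f(t_*)$.
\prfe

\section{Planar scattering solutions}

A field is {\em planar} if $E=|e|^{-2}F(t,\theta)\,e$. In such a field
$\dot\theta=u$, $\dot u=F$, and the transverse motion is free. If
$f=f(t,\theta,v)$, then $\bar f$ solves the one dimensional Vlasov
equation, and $E=\FF f$ means $\partial_\theta F=\kappa(\rho_f-\rho_{\rm av})$.
Everything in this paragraph and the next two applies equally to any
other lattice direction.

Let $\sch$ be the space of smooth functions on $\R\times\T$ with zero
mean in $\theta$, all of whose derivatives decay rapidly in $t$. For
$F\in\sch$ the flow, written in the variables $(\theta-tu,u)$, has
bounded derivatives of all orders and converges rapidly as
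$t\to\pm\infty$. A solution of the Vlasov equation thus has {\em incoming}
and {\em outgoing profiles} $f_\mp=\lim_{t\to\mp\infty}f(t,x+tv,v)$. They
are related by $f_+=f_-\circ S^{-1}$, where $S$ is the scattering map.

We need three elementary facts. An index $k$ denotes Fourier
coefficients in $\theta$, and a {\em wave} is a Schwartz function
$\beta(\theta,u)$ with $\Pi\beta=0$.
\begin{itemize}
\item[(P1)]
By Fourier inversion, $\beta\mapsto\int\beta(\theta-tu,u)\,du$ is a
bijection from the waves onto $\sch$, and
$F\mapsto\int F(t,\theta+tu)\,dt$ is a bijection from $\sch$ onto the
waves.
\item[(P2)]
Let all derivatives of $m(u)$ be $O(\jb u^{-2})$, let $F_j\in\sch$, and
let $\beta_j$ be waves. Define $f_0=m$ and
$(\partial_t+u\partial_\theta)f_j=-\sum_{i=1}^jF_i\,\partial_uf_{j-i}$,
with incoming (or outgoing) profile $\beta_j$. Then $\rho_{f_j}\in\sch$
for $j\geq1$. Indeed, $f_j$ and its time derivatives solve equations of
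the same type, so in the variables $(\theta-tu,u)$ all their derivatives
are $O(\jb u^{-2})$ uniformly in $t$, and we can integrate by parts in
$u$. The sum $\sum_{j\leq N}\tau^jf_j$ differs by $O(\tau^{N+1})$ from the
solution with field $\sum\tau^jF_j$ and profile $m+\sum\tau^j\beta_j$.
\item[(P3)]
If $(F_1)_k(t)=\int a_k(u)e^{-ikut}du$ and $\beta_1$ is incoming, then
$\partial_\theta F_1=\kappa\rho_{f_1}$ is equivalent to
\[
(\beta_1)_k=D_k\,a_k,\qquad
D_k(u):=\frac{ik}{\kappa}+\int_0^\infty e^{ikut}\,\widehat{m'}(kt)\,dt .
\]
If $\mathcal N(m)\leq1/2$, then $|D_k|\geq|k|/(2|\kappa|)$, and division
by $D_k$ maps waves to waves. The same holds for outgoing profiles, with
$-\int_{-\infty}^0$ in place of $\int_0^\infty$.
\end{itemize}

By a {\em scattering solution} $\sol$ we mean a solution on $\R$ of the
one dimensional Vlasov-Poisson system with the following properties. Its
field belongs to $\sch$. Its profiles $\bar g_\pm$ satisfy
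$\|\bar g_\pm\|_k<\infty$ for all $k$, and
$\mathcal N(\Pi\bar g_\pm)\leq1/2$. Finally, the incoming velocity
$U(t,\theta,u)$ of the characteristic through $(\theta,u)$ at time $t$
satisfies
\begin{equation}\label{nofocus}
|\partial_uU-1|\leq1/4\quad\mbox{for } t\leq0 .
\end{equation}
Homogeneous states with zero field are called {\em trivial}.

We regularize $\mu$ by cutting it off, convolving with a narrow Gaussian,
adding a small multiple of $\jb{v_\perp}^{-6}/\cosh u$, and restoring the
mass. This yields $\mu_\delta$ with
$\iint\jb v^2|\mu_\delta-\mu|\leq\delta/2$. As $\delta\to0$ it converges
to $\mu$ in all $W^{k,1}$ and $W^{k,\infty}$, and so do its integrals over
$v_\perp\in B$ and $v_\perp\notin B$. Moreover,
\[
\mu_\delta\geq c_\delta\Omega>0,\qquad\|\mu_\delta\|_k<\infty,\qquad
|m^{(n)}|\leq C_\delta^{n+1}n!\,\varpi\quad\mbox{for } m:=\bar\mu_\delta .
\]
We may assume that $\delta$ is small. In the next lemma and in
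Section~6, constants $C$ are independent of $\delta$ and $\eps$, while
$O_\delta(\cdot)$ and $o(\cdot)$ refer to $\eps\to0$ with $\delta$ fixed.
We fix a real function $\psi\not\equiv0$ of Gevrey order $2$ with support
in $I$.

\begin{lemma}\label{event}
For small $\eps>0$ there exist scattering solutions $\sol_\eps$ and
$\sol_\eps^*$ such that $\Pi\bar g_+$ of either one equals $\Pi\bar g_-$
of the other. Both have the following properties.
\begin{itemize}
\item[{\rm(a)}]
The field is $O(\eps)$ in $\sch$. The maps $S^{\pm1}$ change $u$ by
$\pm\eps\psi(u)\sin\theta+\eps^2a_\pm(\theta,u)+o(\eps^2)$ in every $C^k$.
The smooth functions $a_\pm$ depend only on $\psi$ and vanish for
$u\notin I$.
\item[{\rm(b)}]
$\bar g_\pm$ has the mass of $m$, $\|\bar g_\pm-m\|_k=O_\delta(\eps)$, and
\[
\bigl|\bar g_\mp-\Pi\bar g_\mp-\eps\psi\,
(d\cos\theta\pm\tfrac12m'\sin\theta)\bigr|
\leq C\eps^2\mathbf 1_I+o(\eps^2)\varpi ,
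\]
where $d=d(u)$ is real and smooth with $|d|\leq C$.
\end{itemize}
\end{lemma}

\proof
Let $F_1=\frac1{2\pi}\int\psi(c)\sin(\theta-ct)\,dc$, so that
$\int F_1(t,\theta+tu)\,dt=\psi(u)\sin\theta$, and let $F_2=0$. We use
(P2) with incoming waves $\beta_1,\beta_2$ chosen such that
$\kappa\rho_{f_1}=\partial_\theta F_1$ and $\rho_{f_2}=0$. Since
${\rm Re}\,D_1=\pi m'$, (P3) gives
$\beta_1=\psi\,(d\cos\theta+\frac12m'\sin\theta)$. The modes $\pm1$ of
$F_1$ and $f_1$ only contain time frequencies in $\mp I$. Hence the modes
$\pm2$ of $F_1\partial_uf_1$ only contain frequencies in $\mp2I$, and
$\beta_2$ is supported in $u\in I$. The bounds on $d$, $\beta_1$, $\beta_2$
involve finitely many $L^1$ norms of derivatives of $m$ and are uniform
in $\delta$.

We now use the theorem of Bedrossian, Masmoudi, and Mouhot
\cite[Thm.~1]{BMM}, which holds for both signs of the force, in the
following form. {\em Let $m$ be analytic and rapidly decaying as above,
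with $\mathcal N(m)\leq1/2$, which implies their linear stability
condition. Let the datum be $m+\eps p$, where $p$ has zero mass and
$|\partial^\alpha p|\leq A^{|\alpha|+1}\alpha!^2\varpi$. If $\eps$ is small
in terms of $m$ and $A$, then the solution is global, and
$|\rho_k(t)|\leq C_{m,A}\,\eps\exp(-c\,|kt|^{1/2}-c\,|k|^{1/2})$ for
$k\neq0$ and some $c>0$.} By reflection this holds in both time
directions.

The function
$f_1(0)=\beta_1-m'(u)\int_{-\infty}^0F_1(t,\theta+tu)\,dt$ obeys such
Gevrey bounds, because $d$ is analytic and
$|F_1|\leq Ce^{-c|t|^{1/2}}$. We mollify $f_2(0)$ in $u$ at scale
$\gamma$ with a Gevrey kernel to get $f_2^\gamma$. Let $(f,F)$ be the
solution with datum $m+\eps f_1(0)+\eps^2f_2^\gamma$. The differences
$D=f-m-\eps f_1-\eps^2f_2$ and $F^\flat=F-\eps F_1$ satisfy
$\partial_\theta F^\flat=\kappa\rho_D$ and
\[
(\partial_t+u\partial_\theta)D+F^\flat m'
=-F\partial_uD-F^\flat\partial_u(\eps f_1+\eps^2f_2)-\eps^3F_1\partial_uf_2 .
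\]
On each half line this is a Volterra equation for $F^\flat_k$. Its kernel
$\pm\kappa t\,\hat m(kt)$ decays rapidly and has $L^1$ norm at most $1/2$.

Suppose that $F^\flat=O(\zeta)$ in $\sch$ and that $D=O(\zeta)$ in all
norms $\|\cdot\|_k$, taken in the variables $(\theta-tu,u)$. The Volterra
equation then improves both bounds to
$O(\eps\zeta+\eps^3)+O(\gamma\eps^2)$, where the last constant does not
depend on $\gamma$. Time derivatives are recovered from the equation,
since all moments in $u$ are finite. We start with $\zeta=\eps$, apply
this twice, and let $\gamma\to0$ slowly with $\eps$. The result is
\[
F=\eps F_1+o(\eps^2),\qquad
\bar g_-=m+\eps\beta_1+\eps^2\beta_2+o(\eps^2).
\]

This defines $\sol_\eps$. We let $\sol_\eps^*$ be the solution
$f(-t,-\theta,u)$. Its field $-F(-t,-\theta)$ has the same expansion. Its
profiles are those of $\sol_\eps$, interchanged and reflected, and its
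scattering map is $S^{-1}$ conjugated by the reflection.

The second order change of $u$ under $S$ is
\[
a_+=\int\partial_\theta F_1(t,\theta+tu)
\int_{-\infty}^t(t-t')F_1(t',\theta+t'u)\,dt'\,dt .
\]
For $u\notin I$ we have $F_1(t,\theta+tu)={\rm Re}\,(e^{i\theta}y''(t))$,
where $y$ is a Schwartz function whose spectrum lies on one side of $0$.
Then $\int y''y\,dt=0$ and $\int y''\bar y\,dt$ is real, so $a_+=0$. This
proves (a), and (b) follows from $\bar g_+=\bar g_-\circ S^{-1}$.
\prfe

\section{Hidden perturbations and shadowing}

We call a smooth function $h(x,v)$ {\em hidden} if
$\|\jb{v_\perp}^jh\|_k<\infty$ for all $j,k$, if its Fourier series in $x$
only contains wave vectors with $k_\perp\neq0$, and if
\[
\int h(x-tv_\perp,v)\,dv_\perp=0\quad\mbox{for all } t\leq0,\ x,\ u .
\]
Planar flows commute with the free transverse motion. Hence a hidden
datum generates no density for $t\leq0$ in any planar field, and a datum
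is hidden if and only if its profiles are. Partial Fourier sums with
respect to $k_\perp$ and convolutions in $v_\perp$ preserve this property.

Let $\nu\in\Z^3\setminus\{0\}$ be orthogonal to $e$. We write $v=(v',z)$
with $z$ the component along $\nu$, and $y$ for the position along $\nu$.
The next result says that hidden perturbations can steer the solution
along any sufficiently accurate approximate solution whose field does not
depend on $y$. No linear stability is assumed.

\begin{theorem}\label{shadow}
Let constants $C_k$ and a finite set $\Lambda\subset\Z$ be given. There
exists $N$, depending only on the $C_k$, such that the following holds
for large $T$. Let $E$ be a smooth gradient field on $[0,2T+1]\times\T^3$
which is independent of $y$, and let $f$ solve the Vlasov equation with
this field. Assume:
\begin{itemize}
\item[{\rm(i)}]
$\int\|E\|_\infty dt\leq C_0$. The derivatives of order $k$ of $E$ in
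$(t,x)$, and of order $k\geq1$ of the flow between any two times, are
bounded by $T^{C_k}$.
\item[{\rm(ii)}]
$|\partial_t^j\partial_{x,v}^\alpha f|\leq T^{C_{j+|\alpha|}}\jb u^j\Omega$,
and $f$ only contains wave vectors with $\nu\cdot k\in\Lambda$.
\item[{\rm(iii)}]
$\|\FF f(t)-E(t)\|_{C^1}\leq T^{-N}$ for $t\in[0,2T]$.
\end{itemize}
Then there is a classical solution $f^\sharp$ of {\rm(\ref{vp})} on
$[0,2T]$ such that $f^\sharp(0)-f(0)$ is hidden and
$\|f^\sharp-f\|_0+\|\FF f^\sharp-E\|_\infty\leq1/T$.
\end{theorem}

\proof
We use parameters $\lambda\geq T$ and $a>0$, which will be a large power
of $T$ and a large negative power of $\lambda$. Exponents $C$ depend only
on the $C_k$. Functions of time are cut off smoothly beyond $2T$.
Fields which differ from $E$ by a sufficiently large negative power of
$T$ in $C^k_x$ have flows with polynomial bounds up to order $k$, by
Gronwall's lemma and (i).

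\step{Step 1: Prescribing the $z$-integral.}
Let $Z(s,t)$ be the flow of $E$ on the variables $(x,v')$, with $y$ held
fixed. Let $p(t,x,v')$ be smooth, with zero $y$-average, bounded support
in $v'$, and support in $t\geq0$. Write $p=\sum_{\xi\neq0}p_\xi$, where
$p_\xi$ has frequency $\xi$ in $y$. Then
\[
F(t,x,v)=\sum_{\xi\neq0}\frac{|\xi|}{2\pi}\int e^{i\xi(s-t)z}\,
p_\xi\bigl(s,Z(s,t)(x,v')\bigr)\,ds
\]
solves the Vlasov equation with field $E$, and $\int F\,dz=p$ by Fourier
inversion. Its datum $\mathcal Ep:=F(0)$ has bounded support in $v'$ and
decays rapidly in $z$. It is hidden, because $p$ vanishes for $s\leq0$.
Integration by parts gives $\|\mathcal Ep\|_k\leq T^C\|p\|_{C^{k'}}$, with
$C$ and $k'$ depending on $k$. Taking $p=\varrho(t,x)\chi_0(v')$ with
$\int\chi_0=1$, we can generate any density $\varrho$ with zero
$y$-average.

\step{Step 2: Densities which do not depend on $y$.}
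Choose $q_1,q_2\in\Z^3$ whose projections $q_i'$ span $\nu^\perp$, with
$0<|\nu\cdot q_1|<|\nu\cdot q_2|$ and $\pm\nu\cdot q_i\notin\Lambda$. We
introduce the {\em carrier}
\[
c(t,x)=a\,\zeta(t)\sum_{i}q_i\sin(q_i\cdot x),
\]
where $\zeta$ rises smoothly from $0$ to $1$ on $[0,1/\lambda]$. Consider
a solution with datum $\mathcal Ep$ in the field $E+c$, and let $F^{(1)}$
be its term of first order in $c$. The $y$-average $M$ of
$\int F^{(1)}dz$ vanishes initially and satisfies
\begin{equation}\label{inject}
(\partial_t+v'\cdot\nabla_x+E\cdot\nabla_{v'})M=-{\rm div}_{v'}\jb{c'p}_y .
\end{equation}

Let $\varrho$ be independent of $y$, with zero spatial mean, and let it
vanish for $t\leq2/\lambda$. Define
\[
m_1=-\nabla\Delta^{-1}\partial_t\varrho+\int_0^t\jb{E\varrho}_x\,ds,\qquad
m_2=\nabla\phi+\nabla\phi^T-({\rm div}\,\phi)\,{\rm Id},
\]
where $\Delta\phi=E\varrho-\partial_tm_1$; the right hand side has zero
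mean. Using fixed bump functions in $v'$, choose $M$ with moments
$\varrho,m_1,m_2$ of order $0,1,2$. The left hand side of (\ref{inject})
then has vanishing moments of order $0$ and $1$. It can therefore be
written as $-{\rm div}_{v'}\sum_iJ_iq_i'$, with $J_i$ compactly supported
in $v'$ and $\int J_i\,dv'=0$.

With $p=\frac2a\sum_iJ_i\sin(q_i\cdot x)$ equation (\ref{inject}) holds.
So the datum $\mathcal Ep$ generates no density at order zero in $c$, and
at first order it generates a density with $y$-average $\varrho$. The
remaining first order density is removed by Step~1.

Together with Step 1 this defines a linear map $\mathcal G$ from smooth
densities with zero mean which vanish for $t\leq2/\lambda$ to hidden
data. By Duhamel's formula, for a fixed $k'$,
\begin{equation}\label{control}
\|\mathcal G\varrho\|_2\leq a^{-1}\lambda^C\|\varrho\|_{C^{k'}},\qquad
\|\rho[E+c,\mathcal G\varrho]-\varrho\|_{C^1_x}\leq a\lambda^C\|\varrho\|_{C^{k'}} .
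\end{equation}
Here $F[E',g]$ denotes the solution of the Vlasov equation with field $E'$
and datum $g$, and $\rho[E',g]$ is its density.

The carrier must itself be generated. The first order density response
$\rho^{(1)}$ of $f$ to $c$ has zero $y$-average by the choice of the
$q_i$. By (ii) it is smooth in $(t,x)$ with bounds $a\lambda^C$. We use
Step~1 to generate $\kappa^{-1}{\rm div}\,c-\rho^{(1)}$ by a hidden datum
$g_c$ with $\|g_c\|_2\leq a\lambda^C$. For $g_0=f(0)+g_c$ and
$F_0=F[E+c,g_0]$ this gives
\begin{equation}\label{resid}
\|\FF F_0-E-c\|_{C^1}\leq a^2\lambda^C+T^{-N},\qquad\|F_0\|_2\leq T^C .
\end{equation}

\step{Step 3: A fixed point.}
Let $r=a^{3/2}$, and let $E'$ be a gradient field of norm at most $r$ in
$C([0,2T];C^1)$. Let $\varrho'$ be the first order density response of
$F_0$ to $E'$, extended by zero to $t<0$. By Duhamel's formula and the
continuity equation, $\varrho'$ is Lipschitz in $(t,x)$ with constant
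$T^Cr$. Let $\varrho''$ be its mollification at scale $1/\lambda$, with a
time delay between $2/\lambda$ and $3/\lambda$. Then
\[
\|\varrho''\|_{C^{k'}}\leq\lambda^Cr,\qquad
\|\varrho'-\varrho''\|_{C_x^{1/2}}\leq T^C\lambda^{-1/2}r .
\]
We define
\[
\mathcal TE':=\FF F[E+c+E',\,g_0-\mathcal G\varrho'']-E-c ,
\]
and estimate it by means of $\|\FF F\|_{C^1}\leq C\|\rho_F\|_{C^{1/2}}$.

The difference between $F[E+c+E',g_0]$ and its first order expansion in
$E'$ is at most $T^Cr^2$ in $\|\cdot\|_0$ and $T^Cr$ in $\|\cdot\|_1$. It
thus contributes $T^Cr^{3/2}$. The effect of $E'$ on the solution with
datum $\mathcal G\varrho''$ is at most $T^Cr\|\mathcal G\varrho''\|_2$ in
$\|\cdot\|_1$. With (\ref{control}) and (\ref{resid}),
\[
\|\mathcal TE'\|_{C^1}\leq a^2\lambda^C+T^{-N}+T^C\lambda^{-1/2}r
+a\lambda^Cr+T^Cr^{3/2}+\lambda^Cr^2/a .
\]
We choose first $\lambda$, then $a$, and then $N$, so that this is at
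most $r$.

The solutions which define $\mathcal T$ are bounded in $\|\cdot\|_1$, so
their densities are equi-Lipschitz in $(t,x)$, and they depend
continuously on $E'$ in $\|\cdot\|_0$. Hence $\mathcal T$ is continuous
and compact. By Schauder's theorem it has a fixed point, which is a
solution $f^\sharp$ of (\ref{vp}). Its datum differs from $f(0)$ by the
hidden function $g_c-\mathcal G\varrho''$. The differences $f^\sharp-f$ and
$\FF f^\sharp-E$ are $O(\lambda^Ca^{1/2})$, which is less than $1/(2T)$ if
$a$ was chosen small enough.
\prfe

\section{Revival of a damped wave}

A pair $(\sol,g)$ is {\em admissible} if $\sol$ is a scattering solution
and $g=g(\theta,v)$ has finite norms $\|g\|_k$ and marginal $\bar g_-$.
Transporting the incoming profile $g$ in the field of $\sol$ then yields a
solution of (\ref{vp}); its outgoing profile is denoted by $g_+$. For
hidden $h$, let $[\sol,g+h]$ be the state at $t=0$ which has the incoming
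profile $g+h$ in the field of $\sol$.

We introduce two operations on profiles. Fix $0<\vartheta<1$. Let
$\bn\perp e$ be a unit vector. Let $K\in C^\infty(\T\times\R)$ have zero
mean in its first argument $\varphi$, be independent of its second
argument $\sigma$ for large $|\sigma|$, and satisfy
\begin{equation}\label{doeblin}
K(\varphi,\sigma)=\varphi/\vartheta\quad\mbox{for } 0\leq\varphi\leq2\pi\vartheta .
\end{equation}
The {\em gate} is the operator
\[
Jg(\theta,v):=\frac1{2\pi}\int_\T g\bigl(\theta+K(\varphi,\bn\cdot v),v\bigr)\,d\varphi .
\]
Next let $b=b(u)$ be smooth, complex valued, and compactly supported,
with $|b|<1$. The {\em lens} is the operator
\[
L_bg:=\Pi g+2\,{\rm Re}\sum_{k\geq1}b^kg_k\,e^{-ik\theta}.
\]
It is a reflection composed with a Poisson kernel, so it does not
increase $|g|_*(v):=\sup_x|g(x,v)|$.

The following theorem says that both operations can be realized by the
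system at an arbitrarily small cost in the data. One only pays for the
part $w$ of the next wave which they fail to supply.

\begin{theorem}\label{stage}
Let $(\sol,g)$ be admissible, let $\sol'$ be a scattering solution with
$\Pi\bar g'_-=\Pi\bar g_+$, and let both fields be bounded by $\delta/2$.
Put
\[
w:=\bar g'_--\overline{L_bJg_+},\qquad g':=L_bJg_++w\,\chi(v_\perp),
\]
so that $(\sol',g')$ is admissible. Suppose that $[\sol',g'+h']$ is
escaping for some hidden $h'$. Then for every $\gamma>0$ there is a hidden
$h$ such that $[\sol,g+h]$ is escaping,
\begin{align}
|h_+|_*&\leq|h'|_*+\tfrac2\vartheta|w|_*\,\chi+\gamma\,\Omega,\label{supb}\\
\|h\|_{L^2}^2&\leq\|h'\|_{L^2}^2+\bigl\|\tfrac2\vartheta|w|_*\,\chi\bigr\|_{L^2}^2+\gamma ,
\label{l2b}
\end{align}
where $h_+$ is the outgoing profile of $h$ in the field of $\sol$.
\end{theorem}

\proof
We place $\sol$ at time $0$, a gate pulse at $T/2$, a lens pulse at $T$,
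and $\sol'$ at $2T$. We construct an approximate solution of arbitrary
order, apply Theorem~\ref{shadow}, and let $T\to\infty$.

\step{Step 1: Preparations.}
By Lemma~\ref{open} we may assume that $h'$ contains only finitely many
$k_\perp$. Choose $l\in\Z^3$ with $l\cdot e\neq0$ such that $l_\perp$ is
parallel to none of them and $l/|l_\perp|$ is close to $\bn$. In the
definition of $J$ we replace $\bn\cdot v$ by $l\cdot v/|l_\perp|$. This
only changes $w$ and $g'$ for $u\in{\rm supp}\,b$. As $l/|l_\perp|\to\bn$,
the change of $w$ tends to zero uniformly, and that of $g'$ tends to zero
pointwise and dominated by $C\Omega$. By Lemma~\ref{open} we may
therefore work with the new $J$. Put
\[
\varphi=l\cdot x,\qquad s=l\cdot v,\qquad\nu=e\times l,\qquad m:=\Pi\bar g_+ .
\]
All wave vectors of $h'$ satisfy $\nu\cdot k\neq0$.

Let $\tau=1/T$ and fix a large integer $N$. In this proof $O(\tau^j)$
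means that all derivatives with respect to the displayed variables are
bounded by $\tau^j$ times a power of $\log T$, times the weight $\Omega$
or $\varpi$ in the case of distribution functions. Errors which are
$O(\tau^j)$ for every $j$ are called negligible. In particular, cutting
off at $|u|=\log^2T$ has a negligible effect on densities. Let
$K_T(\varphi,s)$ be $K(\varphi,s/|l_\perp|)$, cut off smoothly for
$|s|\geq\log^3T$, and define $J_T$, $w_T$ accordingly. Then
$\|w_T-w\|_0\to0$.

We label free particles by their position $\theta$ at time $T$ and treat
$P=Tu$ as an additional angle. The {\em mode} $(k,n)$ is
$e^{i(k\theta-nP)}$. As a solution of the free transport equation it reads
\begin{equation}\label{mode}
\exp i\bigl(k\theta-(k(t-T)+nT)\,u\bigr).
\end{equation}
The wave which leaves $\sol$ is $g_+(\theta-P,v)$, and the wave which
enters $\sol'$ must be a function of $\theta+P$. Let $\mathcal A$ be the
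space of functions which only contain modes $(k,n)\neq(0,0)$ with $n=0$
or $k/n\leq1$. Let $\mathcal Q$ be the projection onto the modes with
$n\neq0$ and $k/n\leq-1$. These are the modes which focus during $]T,2T]$.

\step{Step 2: The lens.}
Let $\Gamma(\theta,u)=2\arg(1+b(u)e^{-2i\theta})$. This is a wave with
compact support, and
\begin{equation}\label{blaschke}
e^{i\Gamma}=e^{-2i\theta}\,\mathcal B,\qquad
\mathcal B=\frac{e^{2i\theta}+b}{1+\bar b\,e^{2i\theta}} .
\end{equation}
The Blaschke factor $\mathcal B$ has modulus one, only nonnegative
frequencies, and mean $b$.

By (P1) choose $F_1$ with $\int F_1(t,\theta+tu)\,dt=\Gamma$. By (P3) there
is an outgoing wave $\beta$ with compact support in $u$ which generates
$F_1$ on the background $m$. By (P2) and division by $D_k$ we then find
$F_2,\dots,F_N$ such that the solution with field $\sum\tau^jF_j$ and
outgoing profile $m+\tau\beta$ is self-consistent up to $O(\tau^{N+1})$.
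This field, centered at $t=T$, is the lens pulse. The incoming profile of
this solution is $m^-+\tau\beta^-$, where $\Pi\beta^-=0$ and
$m^-=m+O(\tau^2)$. The function $m^-(u)$ has the mass of $m$. By
self-consistency it also has the momentum of $m$, up to $O(\tau^N)$.

The scattering map of the lens is
\[
(\theta,P,u)\mapsto(\theta,\,P+\Gamma(\theta,u),\,u)+O(\tau),
\]
with increments which do not depend on $P$. Hence it preserves $n$. We
look for an incoming marginal $A\in\mathcal A$ with modes $n\neq0$ whose
image $A^{\rm out}$ satisfies
\begin{equation}\label{target}
\mathcal QA^{\rm out}=(\bar g_-'-m)(\theta+P,u)+O(\tau^N).
\end{equation}

To leading order the mode $(n,n)$, $n>0$, is mapped to
$e^{-in(\theta+P)}\mathcal B^n$, whose projection under $\mathcal Q$ is
$b^ne^{-in(\theta+P)}$. Thus $A_0=(\overline{J_Tg_+}-m)(\theta-P,u)$
satisfies (\ref{target}) up to the defect $w_T(\theta+P,u)+O(\tau)$. A
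defect $R$ in the range of $\mathcal Q$ is removed to leading order by
adding $R(\theta,P+\Gamma,u)$ to $A$. This function belongs to
$\mathcal A$: for $n>0$ and $k\leq-n$, the function
$e^{ik\theta-in\Gamma}=e^{i(k+2n)\theta}\,\overline{\mathcal B}^{\,n}$ only
has frequencies at most $n$. Each such correction gains a factor $\tau$.
After $N$ corrections (\ref{target}) holds, with
\begin{equation}\label{Aform}
A=A_0+w_T(\theta+P+\Gamma,u)+O(\tau).
\end{equation}
So the gate has to deliver the marginal $m^-+\tau\beta^-+A$.

\step{Step 3: The gate.}
By (P1) there is a pulse of size $O(\tau)$, planar in the direction $l$
and centered at $T/2$, which changes $u$ by
$2\tau K_T(\varphi,s)+O(\tau^2)$. Its scattering map is
\[
(\theta,P,\varphi,v)\mapsto(\theta+K_T,\,P+2K_T,\,\varphi,\,v)+O(\tau),
\]
where $\varphi$ refers to time $T/2$ and the increments depend only on
$(\varphi,s)$. Hence it preserves $(k,n)$. Its input will be
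$g_+(\theta-P,v)+X+Y$, where $X$ and $Y$ have zero mean in $\varphi$,
$X\in\mathcal A$, and $Y=Y(\varphi,v)$.

We first construct $X$. Let $\mathcal J$ be the $\varphi$-average of the
shift by $-(K_T,2K_T)$ in $(\theta,P)$, and let $\mathcal J^*$ be that of
the opposite shift. On functions of $\theta-P$ we have $\mathcal J=J_T$.
All modes in $\mathcal A$ have $2n-k\neq0$, so the arc in (\ref{doeblin})
does not contribute to these averages. Hence for $|s|\leq\log^3T$ both
operators have norm at most $1-\vartheta$ on $\mathcal A$, with respect
to the supremum over the angles. Given $W(\theta,P,u)\in\mathcal A$ with
support in $|u|\leq2\log^2T$, put
\[
V=(1-\mathcal J\mathcal J^*)^{-1}(W\chi),\qquad
X_W=V(\theta+K_T,P+2K_T,v)-\mathcal J^*V .
\]
Then $X_W$ has zero mean in $\varphi$, and
$|X_W|\leq\frac2\vartheta\sup_{\theta,P}|W|\,\chi$. The $\varphi$-average of
its image under the gate is $W\chi$, up to an error which is smaller by a
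factor $\tau$.

We apply this to the difference between $\tau\beta^-+A$ and the marginal
which $g_+-\Pi g_+$ delivers, cut off at $|u|=\log^2T$, and correct the
error $N$ times. By (\ref{Aform}),
\begin{equation}\label{Xb}
|X|\leq\tfrac2\vartheta|w_T|_*\,\chi+O(\tau).
\end{equation}

The mode $(0,0)$ has input $\Pi g_++Y$. Its density depends only on its
marginal in the direction $l$. By (P1) and (P2) we choose this marginal of
$Y$, of size $O(\tau)$, such that the gate pulse is self-consistent up to
$O(\tau^{N+1})$. We distribute it over $(u,z)$ with a fixed bump function.

It remains to turn the outgoing mean marginal in the direction $e$ into
$m^-$. The defect is $O(\tau^2)$ and has zero mass. By self-consistency
its momentum is $O(\tau^N)$. Up to admissible errors it therefore equals
$-2\tau j'(u)$, where $j=O(\tau)$ is supported in $|u|\leq2\log^2T$ and
$\int j\,du=0$. We add to $Y$ the function
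\[
j(u)\,\chi_1(s,z)\,K_T(\varphi,s)\big/\jb{K_T^2}_\varphi ,
\]
where $\chi_1$ is a fixed bump function with $\int\chi_1\,dv_\perp=1$.
This function has zero marginal in the direction $l$. So it generates no
density and receives no momentum. It changes the outgoing mean marginal by
$-2\tau j'$, up to an error which is smaller by a factor $\tau$. Again we
iterate. Then $Y=O(\tau)$, and the gate delivers $m^-+\tau\beta^-+A$ up to
$O(\tau^N)$ and negligible cut-off errors.

\step{Step 4: The approximate solution.}
By a convolution we restrict $X$, $Y$, and $h'$ to frequencies at most
$T^{1/2}$ in $v_\perp$, which is a negligible change. Let $E$ be the sum of
the four fields, cut off smoothly to the windows
\[
[0,T/4],\quad[T/4,3T/4],\quad[3T/4,3T/2],\quad[3T/2,2T+1]
\]
near their common endpoints. These cut-offs are negligible as well.

We define a solution $f=f^1+f^2$ of the Vlasov equation with field $E$.
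The datum of $f^1$ is $[\sol,g]$ plus the state at $t=0$ which, in the
field of $\sol$, tends to the free solution $X+Y$. The part $f^2$ is
determined by $f^2(2T)=[\sol',h']$.

For $t\leq T/4$, the $j$-th Fourier mode in $\varphi$ of $X+Y$ has
frequency $j(T/2-t)l_\perp+O(T^{1/2})\neq0$ in $v_\perp$. For
$t\leq3T/4$ the frequencies of $f^2$ in $z$ have size at least $cT$,
because $\nu\cdot k\neq0$ and $E$ does not depend on $y$. Hence
$f(0)-[\sol,g]$ is hidden. Moreover, $f^2$ generates no density for
$t\leq3T/4$. It generates none on $[3T/4,2T]$ either, since the field is
planar there and $h'$ is hidden.

We check the density of $f^1$ window by window. In the first window only
$g$ contributes, and it generates the field of $\sol$.

In the second window we integrate by parts in $u$ at fixed $s$ and $z$.
The motion in this direction is free, and
$|k(t-T)+nT|\geq T/4$ for all modes in $\mathcal A$, cf.\ (\ref{mode}). So
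only the mode $(0,0)$ contributes, and it generates the gate pulse.

In the last two windows, the part of the output of the gate which has
zero mean in $\varphi$ is negligible, by integration by parts in
$v_\perp$. So only the marginal matters.

In the third window the modes $n=0$ generate the lens pulse. Let
$n\neq0$. For $|t-T|\leq T^{1/2}$ the phase in (\ref{mode}) has
$u$-derivative at least $T/2$, unless $|k|\geq T^{1/2}/2$, and such modes
are negligible. For $|t-T|\geq T^{1/2}$ we may use the incoming or
outgoing profile. Since $A\in\mathcal A$ and (\ref{target}) holds, the
same lower bound applies.

In the last window the modes $k=-n$ add up to $\bar g_-'(\theta+P,u)$ and
generate the field of $\sol'$. By (\ref{target}) the other modes satisfy
$n\geq0$ and $k+n\geq1$, or are complex conjugates of such modes. Their
phase in the field of $\sol'$ has the $u$-derivative
\[
k(2T-t)+O(|k|)-(k+n)\,T\,\partial_uU .
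\]
By (\ref{nofocus}) its modulus is at least $(k+n)T/4-O(|k|)$. The higher
derivatives are $O((|k|+n)T)$. So these modes are negligible, too.

Altogether, $\|\FF f-E\|_{C^1}\leq T^{-N+C}$ with $C$ independent of $N$.

\step{Step 5: Conclusion.}
In each window the flow is a free flow composed with maps whose
derivatives are bounded. This gives hypothesis (i) of
Theorem~\ref{shadow}. Near $t=0$ the field is planar, and $f(0)$ is the sum
of a function of $(\theta,v)$ and a function which decays rapidly in
$v_\perp$. Hence the bounds in (ii) hold at $t=0$, and they propagate by
the differentiated Vlasov equation. For large $T$ the exponents $C_k$ do
not depend on $N$, since $N$ only affects constants and logarithms. So we
can fix $N$ such that Theorem~\ref{shadow} applies. It yields a solution
$f^\sharp$ with $f^\sharp(0)=[\sol,g+h]$, $h$ hidden, whose field is less
than $\delta$.

Let $T\to\infty$. At time $2T$ all parts of $f^1$ tend weakly to zero,
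except for the modes $k=-n$ of the $\varphi$-average. By Steps~2 and~3
these converge to the state with incoming profile $L_bJg_++w\chi$. Thus
$f^\sharp(2T)\rightharpoonup[\sol',g'+h']$, and $\|f^\sharp(2T)\|_0$ is
bounded. By Lemma~\ref{open}, $f^\sharp(2T)$ is escaping for large $T$,
and hence so is $f^\sharp(0)$.

The gate and the lens change velocities by $O(\tau)$, so (\ref{supb})
follows from (\ref{Xb}). All flows preserve measure. The function $X+Y$
only has wave vectors with $\nu\cdot k=0$, while $f^2$ has none of these.
They are therefore orthogonal in $L^2$, and (\ref{l2b}) follows.
\prfe

\section{Iteration and proof of the instability}

For an admissible pair we denote by
$G(\theta,u)=\int_{v_\perp\notin B}g\,dv_\perp$ the marginal of the first
group of particles. Now $m=\bar\mu_\delta$ again. We have
\[
\bigl(d^2+(p-\tfrac12m')^2\bigr)-\bigl(d^2+\tfrac14m'^2\bigr)=p\,(p-m').
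\]
By (\ref{signs}) and $|d|\leq C$, there are constants $c_1>0$ and
$\vartheta,b_0\in\,]0,1[$, independent of $\delta$, such that
\begin{equation}\label{gain}
b:=\frac{d+\frac i2m'}{b_0^2(1-\vartheta)^3\bigl(d-i(p-\frac12m')\bigr)}
\quad\mbox{satisfies } |b|<1 \mbox{ on } I'
\end{equation}
whenever $|p-(G^0)'|\leq c_1$ on $I'$. This inequality is what keeps the
cycle going.

\begin{lemma}\label{cycle}
Let $(\sol,g)$ be admissible with $\sol\in\{\sol_\eps,\sol_\eps^*\}$. Assume
that
\[
\|G-\Pi G\|_3\leq\eps^4,\quad\|\Pi G\|_{C^3}\leq C,\quad
\|\Pi G\|_3=O_\delta(1),\quad|(\Pi G)'-(G^0)'|\leq c_1\mbox{ on } I' .
\]
Then three steps as in Theorem~\ref{stage} lead to an admissible pair
$(\tilde\sol,\tilde g)$, where $\tilde\sol$ is the other one of
$\sol_\eps,\sol_\eps^*$, such that
\[
\Pi\tilde G=\Pi(G\circ S^{-1}),\qquad\|\tilde G-\Pi\tilde G\|_3\leq\eps^4 .
\]
In each of the three steps,
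$|w|\leq C\eps^2\mathbf 1_I+o(\eps^2)\varpi$.
\end{lemma}

\proof
The idea is to keep the oscillating part of $g_+$ on $B=B_1\cap B_2$ and
to erase it elsewhere. A gate only selects a strip. So we first conceal
the wave by a rapidly varying phase, which allows us to use trivial
scattering solutions after the first two steps.

Consider three ideal gates which multiply the $k$-th Fourier coefficient,
$k\neq0$, by
\[
(1-\vartheta)\,e^{ikR\,\bn_1\cdot v},\qquad
(1-\vartheta)\,\mathbf 1_{B_2},\qquad
(1-\vartheta)\,\mathbf 1_{B_1}e^{-ikR\,\bn_1\cdot v}.
\]
Each one is realized by a bounded, measurable $K$ which satisfies
(\ref{doeblin}). On the complementary arc we let $K$ equal the desired
shift modulo $2\pi$, or let it wind once linearly if the multiplier is
zero. We obtain zero mean by subtracting a multiple of $2\pi$ on a
suitable subarc. Smoothing, freezing the dependence on $\sigma$ at
infinity, and restoring the mean by a small bump gives admissible
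functions $K$ which converge in $L^1_{\rm loc}$. On a fixed smooth profile
the corresponding operators $J$ converge in
$L^1(dv_\perp;C^k_{\theta,u})$.

Let $\varpi_1\in C_c^\infty(I')$ with $0\leq\varpi_1\leq1$ be equal to $1$
near $I$. The first two lenses have the parameter $b_0\varpi_1$. The third
one has the parameter $b\varpi_1$, with $b$ from (\ref{gain}) and
$p=(\Pi G)'$.

With the ideal gates, the first two functions $w$ are supported in $I'$
and tend to zero in every $C^k$ as $R\to\infty$, by the Riemann-Lebesgue
lemma. We fix $R$ large and then choose good smooth approximations of the
gates. Up to an arbitrarily small error in $L^1(dv_\perp;C^3_{\theta,u})$,
supported in $u\in I'$, we obtain
\[
\tilde g=\Pi g_++(1-\vartheta)^3\,\mathbf 1_B\,
L_{b\varpi_1}L_{b_0\varpi_1}^2(g_+-\Pi g_+)+w\chi .
\]
The identity $\Pi\tilde g=\Pi g_+$ is exact. Since $\chi$ is supported in
$B$, the assertions on $\tilde G$ follow.

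The marginal of $\mathbf 1_Bg_+$ is $\bar g_+-G\circ S^{-1}$. By
Lemma~\ref{event} its oscillating part is
\[
\eps\psi\,\bigl(d\cos\theta+(p-\tfrac12m')\sin\theta\bigr),
\]
up to an error bounded by $C\eps^2\mathbf 1_I+o(\eps^2)\varpi$. By the
choice of $b$, the operator
$(1-\vartheta)^3L_{b\varpi_1}L^2_{b_0\varpi_1}$ maps this term to
$\eps\psi\,(d\cos\theta+\frac12m'\sin\theta)$. This is the leading term of
the incoming wave of $\tilde\sol$. The lenses do not increase the error,
and the bound on the last $w$ follows.
\prfe

\noindent
{\bf Proof of Theorem~\ref{main}.}
Let $s_0>0$ be small and independent of $\delta$, and let
$M=\lfloor s_0/\eps^2\rfloor$. We start from $\sol^0=\sol_\eps$ and
\[
g^0=\mu_\delta+(\bar g_--m)\,\chi ,
\]
and apply Lemma~\ref{cycle} $M$ times. This gives pairs $(\sol^j,g^j)$; let
$G_j$ be the $\theta$-average of the marginal of their first group.

\step{The first group diffuses.}
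Let $U(\theta,u)$ be the second component of $S^{-1}$. By
Lemma~\ref{event} (a), for any function $H(u)$,
\[
\|\Pi H(U)\|_{C^3}\leq(1+C\eps^2)\|H\|_{C^3}.
\]
To see this, differentiate $n\leq3$ times. The coefficient of
$H^{(n)}(U)$ is positive with average $1+O(\eps^2)$. The coefficient of
$H^{(i)}(U)$, $i<n$, is $O(\eps)$ with average $O(\eps^2)$, and
$H^{(i)}(U)=H^{(i)}(u)+O(\eps\|H\|_{C^3})$. The same estimate holds for
$\|\cdot\|_3$, because $\varpi(U)=(1+o(\eps^2))\,\varpi(u)$; recall that
$\varpi=1$ near $I$ and $U=u+o(\eps^2)$ outside $I$.

Hence $\|G_j\|_{C^3}\leq C$ and $\|G_j\|_3=O_\delta(1)$. Taylor's formula
gives $\|G_{j+1}-G_j\|_{C^1}\leq C\eps^2$, so that
$\|G_j-G_0\|_{C^1}\leq Cs_0$. For small $s_0$ and $\delta$ the hypotheses of
Lemma~\ref{cycle} therefore hold for all $j\leq M$. Moreover,
\[
G_{j+1}-G_j=\eps^2\bigl((\Pi a_-)\,G_j'+\tfrac14\psi^2G_j''\bigr)+o(\eps^2)
=\tfrac14\eps^2(\psi^2G_j')'+o(\eps^2).
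\]
Here $\Pi a_-=\frac14(\psi^2)'$, because $H\mapsto\Pi H(U)$ preserves the
integral.

Take $\Psi_0\in C_c^\infty(\R)$ with $\Psi_0'=1$ on $I$. Then
\[
\int\Psi_0\,(G_M-G_0)\,du=-\frac{s_0}4\int\psi^2G_0'\,du+O(s_0^2)+o(1).
\]
By (\ref{signs}), $(G^0)'$ has no zero on $I$. Put
$\Psi(v)=\Psi_0(u)\mathbf 1_{\{v_\perp\notin B\}}$ and $\eps_1=c_2s_0$,
with a small $c_2>0$ independent of $\delta$. If $s_0$, then $\delta$, and
then $\eps$ are small, the state $[\sol^M,g^M]$ is escaping, with $t_*=0$.

\step{The cost in the data.}
We start with $h'=0$ and apply Theorem~\ref{stage} backwards, $3M$ times,
with $\gamma=\eps^4$. This gives a hidden $h$ such that
$f^\circ:=[\sol^0,g^0+h]$ is escaping. By (\ref{l2b}) and
Lemma~\ref{cycle},
\[
\|h\|_{L^2}^2\leq CM\eps^4\leq C\eps^2 .
\]

Next suppose that the hidden part is bounded by
$\alpha\varpi_1\chi+\beta\Omega$ after some of these steps, with
$\alpha\leq C$. Under $S$ the weights $\varpi_1$ and $\varpi$ change by
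$o(\eps^2)\varpi$. By (\ref{supb}) the next step increases $\alpha$ by
at most $C\eps^2$, and it replaces $\beta$ by at most
$(1+o(\eps^2))\beta+o(\eps^2)$. Therefore
\[
|h|\leq Cs_0\,\varpi_1\chi+o(1)\,\Omega .
\]

We have $\mu_\delta\geq c_0$ on $I'\times B$ and
$\mu_\delta\geq c_\delta\Omega$ everywhere, while
$\|g^0-\mu_\delta\|_0=O_\delta(\eps)$. We fix $s_0$ so small that in addition
$Cs_0\|\chi\|_\infty\leq\frac12\min(c_0,\eta)$. For small $\eps$ it follows
that $g^0+h\geq0$, and hence $f^\circ\geq0$.

The datum $f^\circ$ is smooth and has the mass of $\mu$. It arises from
$g^0+h$ by a measure preserving map which changes velocities by
$O(\eps)$. Thus $\|f^\circ-\mu\|_\infty\leq\eta$ for small $\delta$ and
$\eps$. As $\eps\to0$, the difference $f^\circ-\mu_\delta$ is dominated by
a multiple of $\Omega$ and tends to zero in $L^2$. Since $\jb v^2\Omega$ is
integrable, (\ref{small}) holds for small $\eps$. Finally, $f^\circ$ is
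escaping, so the theorem holds with $\eps_0=\eps_1/\|\Psi\|_\infty$.
\prfe

\section{Comments and open problems}

The sign of $\kappa$ plays no role in the proof of Theorem~\ref{main}. In
the gravitational case monotonicity is necessary for stability but not
sufficient, because of the Jeans instability.

The theorem is consistent with nonlinear Landau damping. Our data are
smooth, but their derivatives are very large, and they are not claimed to
be small in any Sobolev norm. In $L^\infty$ we can make the perturbation
smaller than any given $\eta$, but $\eps_0$ then depends on $\eta$. It
would be interesting to find the regularity at which stability sets in.
The time $t_*$ is not effective, since each step uses Lemma~\ref{open}.
Nor do we claim that generic small perturbations escape.

All three space dimensions are used: one for the wave, one for the gate,
and one for the carrier. The corresponding question in lower dimensions
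is not decided here.

We have also not treated the isolated stellar systems of \cite{R02,LMR}.
Their anisotropic steady states have resonances with slopes of both
signs, so one may conjecture that the same converse holds. In that case
the diffusion of a group of stars changes the stationary potential, and
Theorems~\ref{shadow} and~\ref{stage}, which rely on translation
invariance, would have to be replaced.

\end{document}
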